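# Thompson's group $F$ does not have finite decomposition complexity

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that a group of type $FP_\infty$ with straight finite decomposition complexity cannot contain free abelian subgroups of arbitrarily large rank. Hence Thompson's group $F$ has neither finite decomposition complexity nor asymptotic property C. The obstruction is homological and is compatible with Yu's property A: we construct bounded-degree graphs of arbitrarily slow superpolynomial growth without straight finite decomposition complexity. Thus, for spaces of bounded geometry, property A implies neither finite decomposition complexity nor asymptotic property C. Finally, we show that the optimal Hilbert compression function of $F$ is $\sqrt n$ up to a constant factor, answering a question of Arzhantseva, Guba and Sapir.

## 1. Introduction

### Background

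Arzhantseva, Guba and Sapir [AGS] studied Hilbert space embeddings of Thompson's group $F$ with a view to Yu's property A. They constructed a Lipschitz embedding with compression function of order $\sqrt n$, and showed that no Lipschitz embedding does better than $\sqrt n\log n$. Compression $\gg\sqrt n$ would imply property A [GK], and they asked whether it can be achieved [AGS, Question 1.4].

Guentner, Tessera and Yu [GTY1, GTY2] later introduced a general method for proving property A in infinite asymptotic dimension, called *finite decomposition complexity* (FDC). It holds for all countable linear groups and all countable elementary amenable groups, and it has strong consequences for topological rigidity.

We use a weaker condition, due to Dranishnikov and Zarichnyi [DZ]. A collection of subsets of a metric space $X$ is *$R$-disjoint* if distinct members are at distance greater than $R$. For families $\mathcal V,\mathcal V'$ of nonempty subsets of $X$, write $\mathcal V\xrightarrow{R}\mathcal V'$ if every $Y\in\mathcal V$ is the union of the members of two $R$-disjoint subcollections of $\mathcal V'$. The space $X$ has *straight finite decomposition complexity* (sFDC) if for every sequence $0<R_1<R_2<\cdots$ there is a finite chain

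$$\{X\}=\mathcal V_0\xrightarrow{R_1}\mathcal V_1\xrightarrow{R_2}\cdots\xrightarrow{R_n}\mathcal V_n,\qquad \sup_{Y\in\mathcal V_n}\operatorname{diam}Y<\infty. \tag{1}$$

For FDC, an adversary may choose $R_{i+1}$ after seeing $\mathcal V_i$. By [DZ, RR],

$$\text{FDC}\Rightarrow\text{weak FDC}\Rightarrow\text{sFDC}\Rightarrow\text{property A},\qquad \text{asymptotic property C}\Rightarrow\text{sFDC}.$$

Moreover, sFDC is equivalent to countable asymptotic dimension [DV], and it passes to coarsely embedded spaces, in particular to subgroups.

Two basic questions have remained open.

1. Does $F$ have FDC, or at least weak FDC? See [NR, §5].
2. Does property A imply sFDC, or even FDC? See [DZ, §1] and [LWZ, §2].

On the first question, Wu and Chen [WC] showed that $F$ fails FDC for the word metric of its standard *infinite* generating set. That metric is not proper, so their result does not apply to the usual word metric. Dranishnikov and Sapir [DS] showed that $F$ has exponential dimension growth under an exponential bound on the diameters of the pieces; FDC imposes no such bound. Recently $F$ was shown to be nonamenable [OAI, KL] and not weakly amenable [Fu]. Neither property obstructs FDC, as $SL_3(\mathbb Z)$ shows.

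On the second question, to my knowledge every bounded geometry space previously known to fail sFDC also fails property A.

### Results

We answer both questions negatively.

**Theorem A.** *Let $G$ be a group of type $FP_\infty$ over a nonzero commutative ring. If $\mathbb Z^N$ coarsely embeds in $G$ for every $N$, then $G$ does not have sFDC.*

The group $F$ is of type $FP_\infty$ [BG]. It contains $\mathbb Z^N$ for every $N$, generated by $N$ nontrivial elements with disjoint supports. This gives:

**Corollary.** *Thompson's group $F$ has none of the following properties: FDC, weak FDC, sFDC, asymptotic property C, countable asymptotic dimension. The same holds for every countable group containing $F$, including Thompson's groups $T$ and $V$ and the universal diagram group $U$ of [AGS].*

**Theorem B.** *Let $g:\mathbb N\to[1,\infty)$ satisfy $\log g(R)/\log R\to\infty$. There is a connected graph $X$ of degree at most $27$ that does not have sFDC and satisfies*
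$$\sup_{x\in X}|B(x,R)|\le g(R)\quad\text{for all large }R.$$
*If $g$ is subexponential, then $X$ has property A.*

The function $g$ cannot be a polynomial, because graphs of polynomial growth have finite asymptotic dimension [Pa].

We also answer [AGS, Question 1.4] negatively.

**Theorem C.** *Fix a word metric on $F$. There is a constant $C$ such that, for every $1$-Lipschitz map $f$ from $F$ to a Hilbert space and every $n\ge1$, there are $g,h\in F$ with*
$$d(g,h)\ge n\quad\text{and}\quad\|f(g)-f(h)\|\le C\sqrt n.$$

Thus the embedding of [AGS] is optimal up to a constant factor.

We do not decide whether $F$ has property A. Our results show that neither the compression criterion nor any of the decomposition properties above can establish it. They also show that either $F$ fails property A, or $F$ answers negatively the question in [NR, §5] of whether property A implies weak FDC for countable groups.

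### The idea

Theorem A was suggested by Kropholler's theorem that groups of type $FP_\infty$ in his hierarchy $\mathbf H\mathfrak F$ have finite rational cohomological dimension [Kr]. Our proof is different and uses only acyclic carriers.

A chain (1) suggests that $X$ has dimension less than $2^n$. The difficulty is that $R_1$ is fixed before $n$ is known, so the first decomposition seems to carry no information at the larger scales needed later. However, a chain map that vanishes above degree $d$ only has to be constructed up to degree $d+1$. The $FP_\infty$ condition lets us do this at a scale depending only on $d$. After each decomposition, we can therefore transfer the dimension bound to all scales.

## 2. Chains and subdivision

Fix a nonzero commutative coefficient ring $\Lambda$. For a nonempty set $V$, let $C(V)$ be the oriented simplicial chain complex of the full simplex on $V$. It is acyclic, meaning that its reduced homology vanishes, and it is zero in degrees $\ge|V|$. A map of sets $u$ induces a chain map $u_*$. The *support* of a chain is the set of vertices of the simplices occurring in it. All chain maps are assumed to preserve the augmentation.

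For a metric space $X$, let $C^r(X)\subset C(X)$ be spanned by the simplices of diameter at most $r$. Let $C^r_{\le k}(X)$ be its part in degrees at most $k$. Write $N_t(A)$ for the union of the closed $t$-balls centred in $A$. A linear map $f$ on chains has *displacement at most $t$* if $\operatorname{supp}f(\sigma)\subset N_t(\sigma)$ for every simplex $\sigma$.

We use the acyclic carrier theorem [Mu, §13] in the following form.

**Acyclic carriers.** *Let $K$ be an augmented free chain complex with a chosen basis. Assign to each basis element $e$ an acyclic augmented subcomplex $A(e)$ of a target complex, so that $A(e')\subset A(e)$ whenever $e'$ occurs in $\partial e$. Then there is a chain map $f$ with $f(e)\in A(e)$ for all $e$. Any two such maps are joined by a chain homotopy $h$ with $h(e)\in A(e)$.*

**Definition 2.1.** A metric space $X$ is *subdivisible* if there are numbers $r_k$ and $c(k,r)$ such that, for every $k\ge1$ and $r\ge0$, there is a chain map
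$$\rho:C^r_{\le k}(X)\longrightarrow C^{r_k}_{\le k}(X)$$
of displacement at most $c(k,r)$. We call these numbers *control data* for $X$.

The essential point is that $r_k$ does not depend on $r$.

**Lemma 2.2.** *A group $G$ of type $FP_\infty$ over $\Lambda$ is subdivisible in any word metric.*

*Proof.* Such a group is finitely generated. Let $P$ be a resolution of $\Lambda$ by finitely generated free $\Lambda G$-modules. Let $S$ be the standard free resolution, with $S_j=\Lambda[G^{j+1}]$. Choose equivariant chain maps $\alpha:S\to P$ and $\beta:P\to S$.

In degrees at most $k$, the image of $\beta$ is spanned by the translates of finitely many chains. It therefore involves only tuples of diameter at most some $r_k$.

There are finitely many $G$-orbits of tuples of degree at most $k$ and diameter at most $r$. By equivariance, $\beta\alpha$ has bounded displacement on these tuples.

A total order on $G$ gives a chain map $C(G)\to S$, by listing vertices in increasing order. There is also the natural quotient map $S\to C(G)$. Neither map enlarges supports. Composing $\beta\alpha$ with them gives $\rho$. ∎

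## 3. Decompositions bound homological dimension

**Proposition 3.1.** *For any control data there is a sequence $R_1<R_2<\cdots$ with the following property. Suppose $X$ is subdivisible with these data and admits a chain (1) of length $n$ for this sequence. Then for every $r$ there is a chain map $C^r(X)\to C(X)$ of finite displacement that vanishes in degrees $\ge2^n$.*

*Proof.* We define numbers $R_i$ and functions $t_i$ recursively, using only the control data. At the same time we prove the following statement for any decompositions $\mathcal V_0,\dots,\mathcal V_i$ at scales $R_1,\dots,R_i$.

> $(\mathrm H_i)$ For every $r$ there is a chain map $\Phi:C^r(X)\to C(\mathcal V_i)$ that vanishes in degrees $\ge2^i$, such that every $Y\in\operatorname{supp}\Phi(\sigma)$ meets $N_{t_i(r)}(\sigma)$.

Here $C(\mathcal V_i)$ is the chain complex of the full simplex whose vertices are the members of $\mathcal V_i$.

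For $i=0$, use the constant map to the one-element set $\{X\}$, and put $t_0=0$.

Assume $(\mathrm H_i)$. Put
$$k=2^{i+1},\qquad s=r_k,\qquad t=t_i(s)+s.$$
Choose $R_{i+1}$ larger than $s+2t$ and larger than all previous $R_j$. Let $\Phi:C^s(X)\to C(\mathcal V_i)$ be given by $(\mathrm H_i)$, and suppose $\mathcal V_i\xrightarrow{R_{i+1}}\mathcal V_{i+1}$. Fix such a decomposition of each $Y\in\mathcal V_i$.

*Step 1: refining the pieces.* Call $x\in X$ *close* to $Y\in\mathcal V_i$ if some point of $Y$ is within distance $t$ of $x$. In that case choose such a point, and choose a piece $Y[x]\in\mathcal V_{i+1}$ of the decomposition of $Y$ that contains it.

Suppose that $\tau$ has diameter at most $s$ and that all its vertices are close to $Y$. The chosen points are then at mutual distance at most $s+2t<R_{i+1}$. Each of the two $R_{i+1}$-disjoint collections contributes at most one piece, so
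$$|\{Y[x]:x\in\tau\}|\le2. \tag{2}$$

Let $K\subset C(\mathcal V_i)\otimes C^s(X)$ be spanned by the products of simplices $\nu\otimes\tau$ such that $\nu$ has at most $2^i$ vertices and every $x\in\tau$ is close to every $Y\in\nu$. These conditions pass to faces, so $K$ is a subcomplex. Define
$$A(\nu\otimes\tau)=C\big(\{Y[x]:Y\in\nu,\ x\in\tau\}\big)\subset C(\mathcal V_{i+1}).$$
This is an acyclic carrier, so it carries a chain map $\Psi:K\to C(\mathcal V_{i+1})$. By (2), each carrier has at most $2\cdot2^i=k$ vertices. Hence $\Psi$ vanishes in degrees $\ge k$.

*Step 2: a chain map at scale $s$.* Order $X$ totally and consider the Alexander–Whitney chain map
$$\Delta[x_0,\dots,x_m]=\sum_{j=0}^m[x_0,\dots,x_j]\otimes[x_j,\dots,x_m],\qquad x_0<\dots<x_m.$$

Let $\sigma$ have diameter at most $s$. If $Y$ occurs in the image under $\Phi$ of a face of $\sigma$, then $Y$ meets $N_{t_i(s)}(\sigma)$. Every vertex of $\sigma$ is therefore close to $Y$. Since $\Phi$ vanishes in degrees $\ge2^i$, it follows that $(\Phi\otimes1)\Delta$ takes values in $K$.

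We obtain a chain map
$$\Theta=\Psi\circ(\Phi\otimes1)\circ\Delta:C^s(X)\longrightarrow C(\mathcal V_{i+1}).$$
It vanishes in degrees $\ge k$. Each piece occurring in $\Theta(\sigma)$ has the form $Y[x]$ with $x\in\sigma$, so it meets $N_t(\sigma)$.

*Step 3: passing to all scales.* Let $r$ be arbitrary. Since $s=r_k$, subdivisibility gives
$$\rho:C^r_{\le k}(X)\to C^s_{\le k}(X).$$
Define $\Phi'=\Theta\rho$ in degrees at most $k$, and $\Phi'=0$ in higher degrees.

The identity $\partial\Phi'=\Phi'\partial$ holds in degrees at most $k$, because $\Theta$ and $\rho$ are chain maps. In higher degrees both sides are zero, because $\Theta\rho$ already vanishes in degree $k$. So $\Phi'$ is a chain map on all of $C^r(X)$. It satisfies $(\mathrm H_{i+1})$ with
$$t_{i+1}(r)=t+c(k,r).$$
Both $R_{i+1}$ and $t_{i+1}$ depend only on the control data. This completes the induction.

Finally, choose a point in each member of $\mathcal V_n$. Compose the map from $(\mathrm H_n)$ with the induced map $C(\mathcal V_n)\to C(X)$. The result vanishes in degrees $\ge2^n$ and has displacement at most $t_n(r)+\sup_{Y\in\mathcal V_n}\operatorname{diam}Y$. ∎

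**Proposition 3.2.** *In the situation of Proposition 3.1, the following hold.*

*(a) For every $r$ there is $T$ such that each cycle $z\in C^r(X)$ of degree at least $2^n$ bounds a chain in $C^T(X)$ supported in $N_T(\operatorname{supp}z)$.*

*(b) $\mathbb Z^{2^n+1}$ does not coarsely embed in $X$.*

*Proof.* (a) Let $f$ be the map from Proposition 3.1, with displacement at most $t$. Both $f$ and the inclusion $\iota:C^r(X)\to C(X)$ are carried by $\sigma\mapsto C(N_t(\sigma))$. Hence $\iota-f=\partial h+h\partial$ for some $h$ with the same carrier. If $z$ is a cycle of degree at least $2^n$, then $f(z)=0$, so $z=\partial hz$. Take $T=r+2t$.

(b) Put $m=2^n$ and give $\mathbb Z^{m+1}$ the $\ell^\infty$ metric. Suppose $u:\mathbb Z^{m+1}\to X$ is a coarse embedding.

For a positive integer $L$, let $\Sigma$ be the boundary of $[-L,L]^{m+1}$, triangulated with lattice vertices and simplices of diameter at most $1$. Let $z$ be its fundamental cycle. Then $u_*z\in C^r(X)$ for some $r$ independent of $L$. By (a), $u_*z=\partial w$, where $w\in C^T(X)$ is supported in $N_T(u(\Sigma^{(0)}))$ and $T$ is independent of $L$.

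For each $x$ in this neighbourhood, choose $v(x)\in\Sigma^{(0)}$ with $d(x,uv(x))\le T$. Choose $D$, independent of $L$, such that
$$d(u(a),u(b))\le3T\ \Longrightarrow\ \|a-b\|_\infty\le D.$$
Then the simplices of $v_*w$ have diameter at most $D$, and $vu$ moves each vertex of $\Sigma$ by at most $D$.

Let $P$ be the simplicial complex whose simplices are the subsets of $\Sigma^{(0)}$ of diameter at most $2D+1$. The inclusion and $vu$ are contiguous simplicial maps $\Sigma\to P$. So $z$ is homologous in $P$ to $(vu)_*z=\partial v_*w$, and is therefore null-homologous in $P$.

If $L>2D+1$, the convex hull of each simplex of $P$ misses the origin. Linear extension then gives a map $P\to\mathbb R^{m+1}\setminus\{0\}$ that restricts to the inclusion on $\Sigma$. But $z$ generates $H_m(\mathbb R^{m+1}\setminus\{0\};\Lambda)\cong\Lambda\ne0$. This is a contradiction. ∎

**Proof of Theorem A.** By Lemma 2.2, $G$ is subdivisible. If $G$ had sFDC, it would admit a chain (1) for the sequence given by Proposition 3.1. Proposition 3.2(b) would then contradict the hypothesis. ∎

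## 4. Graphs of slow growth

We construct graphs $X_N$, quasi-isometric to $\mathbb Z^N$, whose growth bounds and control data are independent of $N$.

Take $\Lambda=\mathbb Z$. Connected graphs are identified with their vertex sets and carry the path metric. Thus $C^1(\Gamma)$ is the chain complex of the clique complex of $\Gamma$. Lattices and Euclidean spaces carry the $\ell^\infty$ metric, and $Q_z$ denotes the closed cube of side $1$ centred at a lattice point $z$. We use the nerve theorem: the nerve of a finite family of compact convex sets is homotopy equivalent to their union.

**Definition 4.1.** A surjective map $p:\Gamma\to\Gamma'$ of connected graphs is a *$(j,\lambda,B)$-projection*, where $\lambda\ge2$, if:

* **(P1)** Sets of diameter at most $\lambda$ are mapped to cliques. In particular, $p$ is $1$-Lipschitz.
* **(P2)** The preimage of every clique has diameter at most $B$.
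* **(P3)** There is a chain map $s:C^1_{\le j}(\Gamma')\to C^1_{\le j}(\Gamma)$ with $\operatorname{supp}s(\sigma)\subset p^{-1}(\sigma)$.
* **(P4)** There is a $1$-Lipschitz map $\zeta:\Gamma\to\mathbb Z^{2j+1}$, injective on sets of diameter at most $\lambda$, such that $(p,\zeta)$ is injective.

By (P4), $\Gamma$ has degree less than $3^{2j+1}$. The next lemma therefore reduces the degree of a graph to a bound depending only on $j$, while retaining its chains up to degree $j$.

**Lemma 4.2.** *For all integers $j,D\ge1$ and $\lambda\ge2$ there is $B$ such that every connected graph $\Gamma'$ of degree at most $D$ is the target of a $(j,\lambda,B)$-projection.*

*Proof.* Colour $\Gamma'$ with $M=D^2+1$ colours so that distinct vertices at distance at most $2$ have different colours.

Represent the colours by points of $\mathbb R^{2j+1}$ such that any $2j+2$ or fewer are affinely independent. For a nonempty set $A$ of at most $j+1$ colours, let $[A]$ be its convex hull. These simplices form a finite geometric simplicial complex $E$.

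Let $E_a\subset E$ be the set where the barycentric coordinate of the colour $a$ is at least $1/(j+1)$. The compact sets $E_a$ cover $E$, and $E_a\cap[A]=\varnothing$ when $a\notin A$. After dilating the configuration, we may assume that
$$\operatorname{dist}(E_a,[A])>\lambda+1\quad\text{whenever }a\notin A.$$
This configuration depends only on $j,\lambda,D$.

For each lattice point $z$ such that $Q_z$ meets $E$, choose a colour $\kappa(z)$ such that $Q_z$ meets $E_{\kappa(z)}$. Put
$$Z_A=\{z\in\mathbb Z^{2j+1}:Q_z\cap[A]\ne\varnothing\}.$$
Whenever $\kappa(z)$ is defined, the separation above gives
$$\operatorname{dist}(z,Z_A)\le\lambda\ \Longrightarrow\ \kappa(z)\in A. \tag{3}$$

For a clique $\sigma$ of $\Gamma'$ with at most $j+1$ vertices and colour set $A$, define
$$W_\sigma=\{(v,z):v\in\sigma,\ z\in Z_A,\ v\text{ has colour }\kappa(z)\}.$$
By (3), the second coordinate gives a bijection $W_\sigma\to Z_A$. Also $W_\tau\subset W_\sigma$ whenever $\tau\subset\sigma$.

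Let $\Gamma$ have vertex set $\bigcup_\sigma W_\sigma$. Join two distinct vertices if they lie in a common $W_\sigma$ and their second coordinates are at distance at most $1$. Set $p(v,z)=v$ and $\zeta(v,z)=z$. Then $p$ is surjective, $\zeta$ is $1$-Lipschitz, and $(p,\zeta)$ is injective.

*(P3).* The nerve of the cover $\{Q_z\cap[A]\}_{z\in Z_A}$ of $[A]$ is contractible. Through the bijection $W_\sigma\to Z_A$, it is a subcomplex of the clique complex of $\Gamma$ with vertex set $W_\sigma\subset p^{-1}(\sigma)$. These subcomplexes increase with $\sigma$. They form an acyclic carrier, which provides $s$.

*(P2) and connectedness.* Put $b=\max_A|Z_A|$. By the previous paragraph, each $W_\sigma$ is connected, so it has diameter at most $b$. Each point of $p^{-1}(v)$ lies in some $W_\sigma$ containing $W_{\{v\}}$. If $v$ and $v'$ are adjacent, then $W_{\{v,v'\}}$ contains both $W_{\{v\}}$ and $W_{\{v'\}}$. Hence $\Gamma$ is connected, and (P2) holds with $B=3b$.

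*(P1) and (P4).* Consider a path $(v_0,z_0),\dots,(v_m,z_m)$ with $1\le m\le\lambda$, whose $i$-th edge lies in $W_{\sigma_i}$. By (3), each $\sigma_i$ has a vertex $u_i$ of colour $\kappa(z_0)$. The cliques $\sigma_i$ and $\sigma_{i+1}$ share $v_i$, so $u_i$ and $u_{i+1}$ are at distance at most $2$. Having the same colour, they are equal.

Since $u_1=v_0$, both $v_0$ and $v_m$ lie in $\sigma_m$. This proves (P1). If also $z_m=z_0$, then $v_m$ and $v_0$ have the same colour, so they are equal. This proves (P4). ∎

**Lemma 4.3.** *Let $j\ge N$ and let $\lambda\ge2$ be an integer. The coordinatewise map $p(x)=\lfloor x/\lambda\rfloor$ is a $(j,\lambda,2\lambda)$-projection $\mathbb Z^N\to\mathbb Z^N$.*

*Proof.* Conditions (P1) and (P2) are immediate. For (P4), use the inclusion $\mathbb Z^N\subset\mathbb Z^{2j+1}$.

For a clique $\sigma$, the set $\bigcup_{p(x)\in\sigma}Q_x$ is a union of pairwise intersecting axis-parallel cubes of side $\lambda$. These cubes have a common point, so their union is star-shaped. The nerve of $\{Q_x:p(x)\in\sigma\}$ is therefore contractible. These nerves form an acyclic carrier, giving (P3). ∎

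### Proof of Theorem B

Choose integers $2\le\lambda_1<\lambda_2<\cdots$ such that
$$(2R+1)^{(j+2)^2+1}\le g(R)\quad\text{whenever }2R>\lambda_j. \tag{4}$$

Fix $N$. For $j\ge N$, put $\Gamma_j=\mathbb Z^N$ and define $p_j:\Gamma_j\to\Gamma_{j+1}$ by Lemma 4.3 with $\lambda=\lambda_j$. For $j=N-1,\dots,1$ in turn, apply Lemma 4.2 to $\Gamma_{j+1}$ with $D=3^{2j+3}$ and $\lambda=\lambda_j$. We obtain a tower
$$X_N:=\Gamma_1\xrightarrow{p_1}\Gamma_2\xrightarrow{p_2}\Gamma_3\longrightarrow\cdots$$
in which $p_j$ is a $(j,\lambda_j,B_j)$-projection, with $B_j$ independent of $N$. Let $s_j$ and $\zeta_j$ be the maps from (P3) and (P4).

Put $P_j=p_{j-1}\cdots p_1:X_N\to\Gamma_j$ and $b_j=B_1\cdots B_{j-1}$. By surjectivity and (P2), the $P_j$-preimage of a set of diameter at most $m$ has diameter at most $mb_j$, for every integer $m\ge1$. Since $P_N$ is also $1$-Lipschitz, any section of $P_N$ is a coarse embedding of $\mathbb Z^N$ in $X_N$.

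*Common control data.* Given $k$ and $r$, choose $J>k$ with $\lambda_{J-1}\ge r$. By (P1), $P_J$ sends sets of diameter at most $r$ to cliques. Let $q$ be a section of $P_k$, and consider
$$C^r_{\le k}(X_N)\xrightarrow{(P_J)_*}C^1_{\le k}(\Gamma_J)\xrightarrow{s_k\cdots s_{J-1}}C^1_{\le k}(\Gamma_k)\xrightarrow{q_*}C^{b_k}_{\le k}(X_N).$$
The image of a simplex $\sigma$ is supported in $P_J^{-1}(P_J(\sigma))$. This set contains $\sigma$ and has diameter at most $b_J$. So $X_N$ is subdivisible with $r_k=b_k$ and $c(k,r)=b_J$. These data do not depend on $N$.

*Failure of sFDC.* Form $X$ from a ray by joining its $N$-th vertex to one vertex of $X_N$ by an edge, for each $N$. The degree of $X$ is at most $27$, and each $X_N$ is isometrically embedded.

Take the sequence $(R_i)$ given by Proposition 3.1 for the common control data. If $X$ had sFDC, it would admit a chain (1) of some length $n$. Intersect all pieces with $X_N$ for $N=2^n+1$, discarding empty intersections. This gives a chain of length $n$ for $X_N$, contradicting Proposition 3.2(b).

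*Growth.* Let $2R>\lambda_1$, and let $J\ge2$ be least with $\lambda_J\ge2R$. On any $R$-ball of $X_N$, the map
$$(\zeta_1P_1,\dots,\zeta_JP_J)$$
is injective. Indeed, on that ball $\zeta_JP_J(x)$ determines $P_J(x)$. Injectivity of the maps $(p_j,\zeta_j)$ then recovers $P_{J-1}(x),\dots,P_1(x)=x$ in turn.

Each component is $1$-Lipschitz, and $\sum_{j\le J}(2j+1)=J^2+2J$. Hence the ball has at most $(2R+1)^{J^2+2J}$ points.

An $R$-ball of $X$ contains at most $2R+1$ vertices of the ray. It meets at most $2R+1$ of the graphs $X_N$, each within an $R$-ball of that graph. Its size is therefore at most
$$(2R+1)^{J^2+2J+2}\le g(R),$$
by (4) with $j=J-1$.

*Property A.* Suppose $g$ is subexponential. We recall the standard argument. For $\varepsilon>0$, let $\xi_x$ be the probability measure on $X$ proportional to $y\mapsto e^{-\varepsilon d(x,y)}$. For adjacent $x,x'$ we have $\|\xi_x-\xi_{x'}\|_1\le e^{2\varepsilon}-1$.

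For large $S$, the mass of $\xi_x$ outside $B(x,S)$ is at most $\sum_{R>S}g(R)e^{-\varepsilon R}$, which tends to zero independently of $x$. Truncating and renormalising gives probability measures supported within a uniform distance of $x$, with arbitrarily small variation along edges. This is property A. ∎

## 5. The optimal compression of $F$

We use Ball's Markov type inequality [Ba], following its application to compression by Austin, Naor and Peres [ANP]. If $(x_t)$ is a Markov chain on a finite set with symmetric transition matrix and uniform initial distribution, then every Hilbert-valued function $\phi$ satisfies
$$\mathbb E\|\phi(x_n)-\phi(x_0)\|^2\le n\,\mathbb E\|\phi(x_1)-\phi(x_0)\|^2. \tag{5}$$
This follows by diagonalising the matrix and using $1-\theta^n\le n(1-\theta)$ on $[-1,1]$.

We map a lamplighter chain into $F$ so that its steps have bounded mean square length, while it moves at linear speed.

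### Encoding lamps by trees

A finite rooted binary tree determines a dyadic subdivision of $[0,1]$. Two trees with the same number of leaves determine an element of $F$, which maps the intervals of one subdivision affinely onto those of the other. Its word length is at most a constant times the number of leaves [BCS].

Write $SS'$ for the tree with left subtree $S$ and right subtree $S'$, and $\bullet$ for a single leaf. Put $A_0=(\bullet\bullet)\bullet$ and $A_1=\bullet(\bullet\bullet)$.

Let $W=\{0,1\}^m$ be the set of leaves of the complete binary tree of depth $m$. Given a lamp configuration $\eta\in\{0,1\}^W$, replace each leaf $u$ by $A_{\eta(u)}$. For $w\in W$, let $L_1,\dots,L_a$ and $R_1,\dots,R_b$ be the subtrees hanging to the left and to the right of the path from the root to $w$, listed from left to right. Define
$$Z(w,\eta)=\big(\cdots((\bullet L_1)L_2)\cdots L_a\big)\ \Big(A_{\eta(w)}\ \big(R_1(R_2\cdots(R_b\bullet)\cdots)\big)\Big).$$

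All these trees have $3\cdot2^m+2$ leaves. Fix one of them as a reference. Let $\gamma(w,\eta)\in F$ map the subdivision of $Z(w,\eta)$ to the reference subdivision. The distance between $\gamma(w,\eta)$ and $\gamma(w',\eta')$ is then the word length of the element determined by the trees $Z(w,\eta)$ and $Z(w',\eta')$.

**Lemma 5.1.** *There are constants $c_1,C_1>0$, independent of $m$, with the following properties.*

*(a) If $w,w'$ agree outside their last $k$ digits and $\eta,\eta'$ agree outside $\{w,w'\}$, then*
$$d(\gamma(w,\eta),\gamma(w',\eta'))\le C_1(k+1).$$

*(b) For any two states,*
$$d(\gamma(w,\eta),\gamma(w',\eta'))\ge c_1|\{u:\eta(u)\ne\eta'(u)\}|.$$

*Proof.* (a) Consider the subtrees hanging to the left of the common prefix of length $m-k$. Together with the extra left leaf, they form a subtree common to $Z(w,\eta)$ and $Z(w',\eta')$. The same holds on the right.

The remaining leaves lie in at most $2k$ subtrees hanging off the union of the paths to $w$ and $w'$, or among the at most six leaves below $w$ and $w'$. Each of these subtrees occupies the same leaf positions in both trees. Collapsing the common subtrees gives a pair of trees with at most $2k+8$ leaves that represents the same element.

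(b) The subtree $A_{\eta(u)}$ occupies the same three leaf positions in every state. If $\eta(u)\ne\eta'(u)$, the element determined by the two trees is not affine on the corresponding interval, so it has a breakpoint in the interior. These interiors are disjoint for distinct $u$.

The number of breakpoints is subadditive under composition. It is therefore at most a constant times the word length. ∎

### Proof of Theorem C

Given $n$, choose $m$ with $2^m\ge n$. Start from a uniformly random state $(w_0,\eta_0)$. One step of the chain consists of three operations, using fresh independent randomness:

1. Resample the lamp at the current word uniformly.
2. Choose an integer $K\ge0$ with $\mathbb P(K\ge k)=(3/4)^k$, and resample the last $\min(K,m)$ digits of the word uniformly.
3. Resample the lamp at the new word uniformly.

The transition matrix has the form $PP'P$ with $P$ and $P'$ symmetric, so it is symmetric. Put $\gamma_t=\gamma(w_t,\eta_t)$. By Lemma 5.1(a),
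$$\mathbb E\,d(\gamma_0,\gamma_1)^2\le C_1^2\,\mathbb E(K+1)^2=:C_2<\infty.$$
For a $1$-Lipschitz map $f$, inequality (5) gives
$$\mathbb E\|f(\gamma_n)-f(\gamma_0)\|^2\le C_2n. \tag{6}$$

Next we estimate the speed. Given the first $t$ values of $K$, with maximum $k$, the word $w_t$ is obtained from $w_0$ by resampling its last $\min(k,m)$ digits uniformly. Hence
$$\mathbb P(w_t=w_0)\le2^{-m}+\sum_{k\ge0}2^{-k}\big(1-(3/4)^{k+1}\big)^t.$$
Summing over $t$ gives
$$\sum_{t=0}^{n-1}\mathbb P(w_t=w_0)\le1+\sum_{k\ge0}2^{-k}(4/3)^{k+1}=5.$$

Let $Q$ count the pairs $0\le s,t<n$ with $w_s=w_t$. By stationarity, $\mathbb EQ\le10n$. By Cauchy–Schwarz, at least $n^2/Q$ distinct words are visited. By Jensen's inequality, their expected number is at least $n/10$.

Let $H$ be the number of lamps at which $\eta_n$ and $\eta_0$ differ. Given the sequence of words, each visited lamp differs with probability $1/2$. Thus $\mathbb EH\ge n/20$. Since $H\le n+1\le2n$,
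$$\mathbb P(H\ge n/40)\ge1/80.$$

By (6) and Lemma 5.1(b), some outcome therefore satisfies
$$d(\gamma_0,\gamma_n)\ge c_1n/40,\qquad\|f(\gamma_0)-f(\gamma_n)\|^2\le80C_2n.$$
Replacing $n$ by $\lceil40n/c_1\rceil$ proves the theorem. ∎
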